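\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hd}{\mathcal{H}^d}
\newcommand{\cp}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\newcommand{\D}{\mathrm{D}^2}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
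\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LC}{Conv_{ld}}
\DeclareMathOperator{\LP}{Conv_{lp}}

\begin{document}
\title{A Characterization of Affine Surface Areas and Curvature Integrals without Invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Upper semicontinuous valuations on convex bodies are studied without assuming invariance under any group. Such a valuation is shown to vanish on all bodies of zero affine surface area if and only if it is the integral, over the positively curved part of the boundary, of a function of the point, the normal and the second fundamental form. If it is only known to vanish on polytopes, then each of its weighted averages over the motion group is a curvature integral over the normal bundle, and the integrals that arise belong to a class which is characterized completely. The consequences include a characterization of general functional affine surface areas and Hadwiger theorems for upper semicontinuous valuations in spherical and hyperbolic space.
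\end{abstract}

\section{Introduction and Statement of the Main Results}

Let $n\ge2$ and $d=n-1$, and write $\K^n$ for the space of convex bodies in $\R^n$ with the Hausdorff metric. At $\Hd$-almost every boundary point $x$, a body $K$ with interior points has an outer unit normal $u_K(x)$ and a second fundamental form $S_K(x)$, which we regard as a positive semidefinite operator on $u_K(x)^\perp$. Its \emph{affine surface area} \cite{SW} is
\[
\Omega(K)=\int_{\bd K}(\det S_K(x))^{\frac1{n+1}}\dif\Hd(x).
\]
For bodies without interior points we set $S_K=0$. The functional $\Omega$ is upper semicontinuous \cite{Lutwak91}, and it is a \emph{valuation} \cite{Schuett}. This means that it satisfies
\[
\Phi(K\cup L)+\Phi(K\cap L)=\Phi(K)+\Phi(L)
\]
for all convex bodies $K,L$ with convex union. All valuations in this paper are real-valued. Ludwig and Reitzner found the following affine counterpart of Hadwiger's characterization of the intrinsic volumes $V_0,\dots,V_n$.

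\begin{theorem}[\cite{Ludwig99,LR99}]
The upper semicontinuous valuations on $\K^n$ that are invariant under volume-preserving affine maps are the functionals $c_0V_0+c_1V_n+c_2\Omega$ with $c_0,c_1\in\R$ and $c_2\ge0$.
\end{theorem}

Affine surface area has many relatives that are again upper semicontinuous valuations, but have less symmetry or none. Among them are the $L_p$ affine surface areas \cite{Lutwak96}, Ludwig's curvature integrals \cite{Ludwig01}, weighted affine surface areas \cite{BLW}, and the floating area in spherical and hyperbolic space \cite{BW}. The known classification theorems all rely on a group. They concern $\mathrm{SL}_n(\R)$ acting on bodies with the origin in their interiors \cite{LR10,HP}, and the motion group of the Euclidean plane \cite{Ludwig00}.

The situation for functions is similar. Let $\LC(\R^d)$ consist of the proper, lower semicontinuous convex functions whose domain is compact and which are Lipschitz in its interior. Let $\LP(\R^d)$ consist of those whose domain is a polytope. Valuations on these spaces are defined with pointwise minimum and maximum in place of union and intersection, and \emph{$\tau$-convergence} is epi-convergence with bounded Lipschitz constants. Ba\^eta \cite{Baeta1,Baeta} classified the $\tau$-upper semicontinuous valuations on $\LP(\R^d)$ that are invariant under volume-preserving affine maps and under the addition of affine functions. Apart from constants and the volume of the domain, they are integrals of concave functions of $\det\D v$, such as
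\[
\Omega_{\rm func}(v)=\int_{\dom v}(\det\D v(\xi))^{\frac1{d+2}}\dif\xi .
\]
Many functional affine surface areas in use have integrands that depend also on $\xi$, $v$ or $\nabla v$ (see \cite{BL,CFGLSW,STTW}), and they lack these invariances.

This raises the question whether the integral form of all these functionals is due to symmetry at all, or is already forced by semicontinuity and the valuation property. Our first result is a Radon--Nikodym theorem for valuations. It involves no invariance, no growth condition and no locality assumption.

\begin{theorem}\label{RN}
Let $\Phi$ be an upper semicontinuous valuation on $\K^n$. Then $\Phi$ vanishes on every body with $\Omega(K)=0$ if and only if there is a Borel function $\zeta(x,u,S)\ge0$, equal to zero for $\det S=0$, such that
\begin{equation}\label{eqRN}
\Phi(K)=\int_{\bd K}\zeta\bigl(x,u_K(x),S_K(x)\bigr)\dif\Hd(x)
\end{equation}
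for every $K\in\K^n$.
\end{theorem}

The functional version reads as follows.

\begin{theorem}\label{func}
Let $Z$ be a $\tau$-upper semicontinuous valuation on $\LP(\R^d)$ or on $\LC(\R^d)$. Then $Z$ vanishes on every function with $\Omega_{\rm func}(v)=0$ if and only if there is a Borel function $\zeta(\xi,t,z,A)\ge0$, equal to zero for $\det A=0$, such that
\[
Z(v)=\int_{\dom v}\zeta\bigl(\xi,v(\xi),\nabla v(\xi),\D v(\xi)\bigr)\dif\xi
\]
for every $v$ in the space.
\end{theorem}

We next assume only that $\Phi$ vanishes on polytopes. For $n\ge3$ this admits valuations of a different kind. The integral of $(\tr S_K)^{1/2}$ over $\bd K$ is positive on a circular cylinder. The integral over the unit sphere of the square root of the sum of the principal radii is positive even on a disc. Vanishing and infinite curvatures must therefore be treated together, and the boundary has to be replaced by the normal bundle.

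Let $\X$ be the Euclidean, spherical or hyperbolic space of dimension $n$. Let $G$ be its group of orientation-preserving isometries, with Haar measure $\dif g$, and let $\Sigma$ be its unit tangent bundle, with the Sasaki metric. Convex bodies on the sphere are required to lie in an open hemisphere. We denote by $\V$ the set of upper semicontinuous valuations on the convex bodies of $\X$ that vanish on polytopes.

The \emph{normal bundle} $\Nor K\subset\Sigma$ consists of the pairs $a=(x,u)$ such that $u$ is an outer unit normal of $K$ at $x$. At $\Hd$-almost every $a\in\Nor K$ there are generalized principal curvatures $k_1,\dots,k_d\in[0,\infty]$. Let $B_K(a)$ be the symmetric operator on $u^\perp$ that has the eigenvalues $k_i/(1+k_i)\in[0,1]$ in the principal directions, and put
\[
\dif\sigma_K=\det\bigl(B_K^2+(I-B_K)^2\bigr)^{-1/2}\dif\Hd\quad\text{on }\Nor K .
\]
In $\R^n$, these are the second fundamental form and the area element of the parallel body $K+B^n$ at the point $x+u$, where $B^n$ is the unit ball. Let $\mathcal B$ be the bundle of all pairs $(a,B)$, where $a=(x,u)\in\Sigma$ and $B$ is a symmetric operator on $u^\perp$ with $0\le B\le I$. A continuous function $f$ on $\mathcal B$ defines the \emph{curvature integral}
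\[
\Psi_f(K)=\int_{\Nor K}f\bigl(a,B_K(a)\bigr)\dif\sigma_K(a).
\]
For bodies of class $C^2$ this is the integral \eqref{eqRN} with integrand
\[
\hat f(a,S)=\det(I+S)\,f\bigl(a,S(I+S)^{-1}\bigr).
\]

We call $f$ \emph{admissible} if it is continuous and non-negative, vanishes whenever $B$ is an orthogonal projection, and satisfies
\begin{equation}\label{qc}
\int_{u^\perp}\bigl(\hat f(a,S+\D\phi(\xi))-\hat f(a,S)\bigr)\dif\xi\le0
\end{equation}
for all $a\in\Sigma$, $S>0$ and $\phi\in C_c^\infty(u^\perp)$ with $S+\D\phi>0$. Condition \eqref{qc} is quasiconcavity in the sense of Morrey \cite{Morrey} and Meyers \cite{Meyers}. It holds, for instance, if $\hat f(a,S)$ is a concave function of the minors of $S$.

Finally, let $\Sing K$ be the compact set of all $a\in\Nor K$ that have no neighborhood in which $\Nor K$ agrees with the normal bundle of a polytope. We call $\Phi\in\V$ \emph{regular} if, for every convex body $K_0$ and every $\eps>0$, there is a neighborhood of the identity in $G$ on which
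\[
|\Phi(gK)-\Phi(K)|\le\eps\,(\diam\Sing K)^d
\]
for all bodies $K\subset K_0$ with interior points.

\begin{theorem}\label{main}
\begin{itemize}
\item[\rm(a)] A functional $\Phi$ is a regular element of $\V$ if and only if $\Phi=\Psi_f$ for an admissible function $f$. This function is unique.
\item[\rm(b)] For every $\Phi\in\V$ and every non-negative $\alpha\in C_c(G)$, the average
\[
\Phi_\alpha(K)=\int_G\alpha(g)\,\Phi(gK)\dif g
\]
is a regular element of $\V$, and hence a curvature integral.
\end{itemize}
\end{theorem}

Thus every element of $\V$ is, in the weak sense, a curvature integral whose coefficients are measures (see Corollary~\ref{kin}). The averaging cannot be omitted. Indeed, let $\mu\ne0$ be a finite measure without atoms on the normal bundle of a ball. Then $K\mapsto\mu(\Nor K)$ belongs to $\V$, but a continuous integrand for it would vanish outside a nowhere dense set.

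Invariant valuations are trivially regular, and for them the assumption on polytopes can be removed.

\begin{corollary}\label{hadwiger}
A functional $\Phi$ on the convex bodies of $\X$ is an upper semicontinuous and $G$-invariant valuation if and only if
\[
\Phi=c_0V_0+\dots+c_nV_n+\Psi_f,
\]
where $V_0,\dots,V_n$ are the intrinsic volumes of $\X$, the $c_j$ are real constants, and $f$ is an admissible function that depends only on the eigenvalues of $B$.
\end{corollary}

In spherical and hyperbolic space of arbitrary dimension, even the continuous invariant valuations were classified only recently, by Knoerr \cite{KnoerrS,KnoerrH} and, for the sphere, by Wang and Wu \cite{WW}. Corollary~\ref{hadwiger} extends these classifications, on convex bodies, to upper semicontinuous valuations such as the floating area. Integral representations without invariance are known for continuous valuations on star bodies \cite{TV}. We are not aware of an earlier one for semicontinuous valuations on convex bodies. We do not determine which Borel functions $\zeta$ make \eqref{eqRN} finite and upper semicontinuous; Theorem~\ref{main} does so for integrands that are continuous on $\mathcal B$.

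Two ideas in the proofs are borrowed. Placing small pieces of a boundary along a curved body and then appealing to semicontinuity goes back to Ludwig and Reitzner \cite{LR99}, and is also used in \cite{Baeta}. Defining the integrand by the blow-up of a local extremal problem is the method of Bouchitt\'e, Fonseca and Mascarenhas \cite{BFM}. That method starts from a functional which is already a measure, whereas a valuation gives only one number per body. Our substitute is a set function on $\Sigma$. It is superadditive on sets in strictly convex position, and it is subadditive under cuts both in the point and in the normal. The two kinds of cuts allow us to localize $\Phi$ inside faces and inside normal cones.

Section~\ref{background} contains the geometric tools. In Section~\ref{consequences} we deduce Theorem~\ref{func} and the corollaries from Theorems~\ref{RN} and~\ref{main}, which are proved in Section~\ref{proofs}. The proofs of two auxiliary results that follow familiar lines are deferred to Appendix~\ref{appendix}.

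\section{Background}\label{background}

We write $E^\eta$ for the closed $\eta$-neighborhood of a set $E$, and $|W|$ for the Lebesgue measure of $W\subset\R^d$. We put $C=[-\frac12,\frac12]^d$. Sets $E_k$ \emph{accumulate in} a compact set $E$ if every neighborhood of $E$ contains all but finitely many of them. We set $\Phi(\emptyset)=0$ and $\diam\emptyset=0$. Since polytopes are dense, every $\Phi\in\V$ is non-negative.

\subsection{Charts and Normal Bundles}\label{charts}

A \emph{chart} is a Cartesian coordinate system of $\R^n$, the gnomonic projection of an open hemisphere, or a Beltrami--Klein model. It maps an open part of $\X$ onto an open convex subset of $\R^n$ and preserves convex bodies and polytopes. Every body lies in a chart. Motions and changes of chart are projective maps.

We think of $a\in\Sigma$ as a point together with a hyperplane through it and a choice of its outer side. In this way projective maps act on $\Sigma$. In a chart we write $a=(x_a,u_a)$, where $u_a$ is the Euclidean unit normal, and $x(E)=\{x_a\mid a\in E\}$. On compact sets, the Euclidean distance $|a-b|$ is comparable to the distance in $\Sigma$.

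We use the following standard facts (see \cite{Zaehle,Hug} and \cite[Sections 2.6 and 4.2]{Schneider}). In a chart, $a\mapsto x_a+u_a$ is a bi-Lipschitz map from $\Nor K$ onto the $C^{1,1}$ hypersurface $\bd(K+B^n)$. So a ball of small radius $r$ centered on $\Nor K$ has $\sigma_K$-measure comparable to $r^d$, uniformly for $K$ contained in a fixed body. In particular, the theorems of Vitali and Lebesgue hold on $\Nor K$. If $K_k\to K$, then the sets $\Nor K_k$ accumulate in $\Nor K$, and $\sigma_{K_k}\to\sigma_K$ weakly.

We call $a\in\Nor K$ a \emph{normal element} if $\Nor K$ has a tangent plane at $a$. Almost every $a$ is normal, and the tangent plane is
\[
\bigl\{\bigl((I-B_K(a))w,\;B_K(a)w\bigr)\mid w\in u^\perp\bigr\}
\]
in terms of the horizontal and vertical subspaces. Let $N^+(K)$ be the set of normal elements with $0<B_K(a)<I$. Up to null sets, $a\mapsto x_a$ identifies $N^+(K)$ with the set of boundary points where $\det S_K>0$, and there $B_K=S_K(I+S_K)^{-1}$ and $\dif\sigma_K=\det(I+S_K)\dif\Hd$. We also need the following.
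\begin{itemize}
\item[(E)] A boundary point with $\det S_K>0$ is an extreme point of $K$. If $L\subset K$, then $S_L=S_K$ almost everywhere on $\bd L\cap\bd K$.
\end{itemize}

A curvature integral is the integral over $\Nor K$ of a continuous function of the point and the tangent plane. Hence, in a chart, $\Psi_f$ is a Euclidean curvature integral with a continuous integrand. At a fixed $a$, the second fundamental forms for the two metrics are proportional as quadratic forms, and so are the area elements of the boundary. Therefore admissibility does not depend on which of the two metrics is used.

\subsection{Moreau Envelopes and Blow-up}

Fix a standard chart, whose metric is Euclidean to first order at the origin, and let $a_0=(0,-e_n)$. Let $J=\R^d\times\R\times\R^d$, where $(\xi,t,z)\in J$ stands for the point $(\xi,t)$ with outer normal in the direction $(z,-1)$. The linear maps $\Delta_r(\xi,t)=(r\xi,r^2t)$, $r>0$, and the group $H$ of affine maps
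\[
(\xi,t)\mapsto(\xi_0+\xi,\;t_0+t+\langle z_0,\xi\rangle)
\]
act on $J$ and send $z$ to $rz$ and to $z_0+z$, respectively. On epigraphs, $H$ acts by translations and by the addition of affine functions.

For $m\in C^1(\R^d)$ put
\[
\gamma_m(w)=\bigl(w-\nabla m(w),\;m(w)-\tfrac12|\nabla m(w)|^2,\;\nabla m(w)\bigr)\in J .
\]
If $m_r(w)=r^{-2}m(rw)$, then $\gamma_m(rw)=\Delta_r\gamma_{m_r}(w)$. For $\beta\in[0,1]^d$ and $m(w)=\frac12\sum\beta_iw_i^2$ we write $\gamma_\beta$. If $\D m=\diag\beta$ on $w_0+C$, then $\gamma_m(w_0+C)$ is the image of $\gamma_\beta(C)$ under the element of $H$ with $(\xi_0,t_0,z_0)=\gamma_m(w_0)$.

A \emph{frame} for $(a,B)\in\mathcal B$ is a pair $(g,\beta)\in G\times[0,1]^d$ such that $g$ maps $(a_0,\diag\beta)$ to $(a,B)$. The resulting map $G\times[0,1]^d\to\mathcal B$ is continuous, proper and onto.

Let $a$ be a normal element of $K$, and let $(g,\beta)$ be a frame for $(a,B_K(a))$. Near the origin, the lower boundary of $g^{-1}K$ is the graph of a convex function $v$ with values in $[0,\infty]$. Its Moreau envelope $m(w)=\min_\xi(v(\xi)+\frac12|w-\xi|^2)$ is of class $C^{1,1}$ with $0\le\D m\le I$, and $\gamma_m$ parametrizes the triples $(\xi,v(\xi),z)$ with $z\in\partial v(\xi)$ (see \cite{RW}). So $\psi=g\circ\gamma_m$ is a bi-Lipschitz parametrization of $\Nor K$ near $a=\psi(0)$. Since $a$ is normal, $\nabla m$ is differentiable at $0$ with derivative $\diag\beta$. Hence, as $r\to0$,
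\begin{equation}\label{blowup}
\Delta_r^{-1}g^{-1}\psi(rw)\to\gamma_\beta(w)\ \text{ locally uniformly},\qquad
\sigma_K(\psi(rW))=(|W|+o(1))\,r^d
\end{equation}
for bounded Borel sets $W$. The second relation follows from the area formula and the choice of the density of $\sigma_K$.

\subsection{Polytopal Parts and Separation}

In this subsection we work in a chart, and $L$ is a body with interior points and support function $h_L$.

\begin{lemma}\label{local}
A unit vector $u$ is not the normal of an element of $\Sing L$ if and only if $h_L$ is piecewise linear near $u$. A point $y\in L$ is not in $x(\Sing L)$ if and only if $L$ agrees with a polytope near $y$.
\end{lemma}

\begin{proof}
Both conditions are clearly sufficient. Suppose that $u$ is not the normal of an element of $\Sing L$. By compactness, the elements of $\Nor L$ with normal near $u$ lie in the normal bundles of finitely many polytopes. For almost every $u'$ near $u$, the point $\nabla h_L(u')\in L$ is then a vertex of one of these polytopes. So $h_L$ is a maximum of finitely many linear functions near $u$. The second statement follows by polarity with respect to an interior point.
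\end{proof}

\begin{lemma}\label{soft}
Let $\chi$ be a convex Lipschitz function on $\R^n$, and let $A\subset L\cap\{\chi<0\}$ be compact. There are polytopes $P$ arbitrarily close to $L$ with $A\subset\interior P$ and $P\cap\bd L\subset\{\chi<0\}$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_L$ be the gauge of $L$ with respect to an interior point. The open convex set $\{\|\cdot\|_L+s\chi<1\}$ contains $A$, meets $\bd L$ only where $\chi<0$, and tends to $L$ as $s\downarrow0$. Approximate it by polytopes from the inside.
\end{proof}

Put $\delta(a,b)=\langle x_a-x_b,u_a\rangle$. Two compact sets $E,E'\subset\Sigma$ are \emph{separated} if $\delta(a,b)>0$ and $\delta(b,a)>0$ for all $a\in E$ and $b\in E'$. Small neighborhoods of separated sets are separated. Projective maps multiply $\delta$ by a continuous positive factor, so they preserve separation.

On $J$, the function $\delta(a,b)$ is a positive multiple of $t_b-t_a-\langle z_a,\xi_b-\xi_a\rangle$. If $m(w)=\sum m_i(w_i)$ with $m_i\in C^{1,1}(\R)$, then for $a=\gamma_m(w)$ and $b=\gamma_m(w')$ this expression equals
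\begin{equation}\label{tensor}
\sum_{i=1}^d\int_{w_i}^{w_i'}\bigl(m_i'(s)-m_i'(w_i)\bigr)\bigl(1-m_i''(s)\bigr)\dif s .
\end{equation}
If $0\le m_i''\le1$, then every term is non-negative. The $i$-th term is positive as soon as $0<m_i''<1$ on some interval between $w_i$ and $w_i'$.

Let $\varrho(a,b)=\max\{|a-b|,|\delta(a,b)|^{1/2}\}$. If $a$ and $b$ belong to one normal bundle, then $0\le\delta(a,b)\le\langle x_a-x_b,u_a-u_b\rangle$, and so $\varrho(a,b)=|a-b|$.

\begin{lemma}\label{sep}
Let $0<\kappa\le1$, and suppose that $s=|c-c'|>0$ and $\delta(c,c')\ge\kappa s^2$. If $\varrho(b,c)$ and $\varrho(b',c')$ are at most $\kappa s/7$, then $\delta(b,b')>0$.
\end{lemma}

\begin{proof}
We have
\[
\delta(b,b')=\delta(c,c')+\delta(b,c)-\delta(b',c')+\langle x_c-x_{c'},u_b-u_c\rangle+\langle x_{c'}-x_{b'},u_b-u_{b'}\rangle .
\]
With $\rho=\kappa s/7$, the right side is at least $\kappa s^2-4\rho^2-2\rho s>0$.
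\end{proof}

\section{Functional Results and Other Consequences}\label{consequences}

In this section we take Theorems~\ref{RN} and~\ref{main} for granted.

\begin{proof}[Proof of Theorem~\ref{func}]
The representation clearly implies the vanishing property. Assume the latter. Then $Z$ vanishes on functions with lower-dimensional domain, so it is additive when the domain is cut by a hyperplane.

For $R\in\mathbb N$ and $K\in\K^{d+1}$, define $v_K^R\in\LP(\R^d)$ on the domain $[-R,R]^d$ by
\[
v_K^R(\xi)=\min_{(\xi',t)\in K}\bigl(t+R\|\xi-\xi'\|_1\bigr)=\max_{z\in[-R,R]^d}\bigl(\langle\xi,z\rangle-h_K(z,-1)\bigr).
\]
Let $K\cup L$ be convex, so that $h_{K\cap L}=\min\{h_K,h_L\}$. The first expression gives $v^R_{K\cup L}=\min\{v_K^R,v_L^R\}$, and the second gives $v^R_{K\cap L}=\max\{v_K^R,v_L^R\}$. Since $K\mapsto v_K^R$ is $\tau$-continuous, $\Phi_R(K)=Z(v_K^R)$ is an upper semicontinuous valuation.

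At almost every point where the graph of $v_K^R$ is not in $\bd K$, some partial derivative of $v_K^R$ equals $\pm R$. So $\det\D v_K^R=0$ almost everywhere on this set. Together with (E), this shows that $\Phi_R(K)=0$ if $\Omega(K)=0$. Thus Theorem~\ref{RN} applies to $\Phi_R$.

Let $v\in\LP(\R^d)$ have a full-dimensional domain $P$, and let $K$ be its epigraph, truncated at a height above $\max_Pv$. For large $R$ we have $v_K^R=v$ on $P$ and $\det\D v_K^R=0$ almost everywhere outside $P$. Cutting along the facets of $P$ gives $Z(v)=\Phi_R(K)$. Writing \eqref{eqRN} in graph coordinates, we obtain
\[
Z(v)=\int_P\zeta_R(\xi,v,\nabla v,\D v)\dif\xi\qquad\text{for }R\ge R_0(v),
\]
where $\zeta_R\ge0$ is a Borel function that does not depend on $v$ and vanishes on singular matrices. The same $R_0(v)$ works for the restrictions of $v$ to all cubes in $P$. Hence the integrands agree almost everywhere on $P$ for $R\ge R_0(v)$. We may therefore take $\zeta=\liminf_{R\to\infty}\zeta_R$, with infinite values replaced by $0$.

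Finally, let $v\in\LC(\R^d)$ have a full-dimensional domain $A$. Exhaust $\interior A$ by an increasing sequence of polytopes $P_k$. The restrictions $v|_{P_k}$ are $\tau$-convergent to $v$, so $Z(v)\ge\lim Z(v|_{P_k})$. Let $v_k$ be the convex envelope of the restriction of $v$ to $A\setminus\interior P_k$. It agrees with $v$ on this set, and therefore has the same Lipschitz constant. The $v_k$ are $\tau$-convergent to the convex envelope of $v|_{\bd A}$, whose Hessian is singular almost everywhere. Cutting along the facets of $P_k$ gives
\[
Z(v)-Z(v|_{P_k})=Z(v_k)-Z(v_k|_{P_k})\le Z(v_k),
\]
and $\limsup Z(v_k)\le0$. So $Z(v)=\lim Z(v|_{P_k})$, and monotone convergence completes the proof.
\end{proof}

The $L_p$ affine surface areas are defined only on the space $\K_0^n$ of bodies with the origin in their interiors. This case is covered as well.

\begin{corollary}
Theorem~\ref{RN} remains true with $\K_0^n$ in place of $\K^n$.
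\end{corollary}

\begin{proof}
Let $Q_k=[-1/k,1/k]^n$. By (E), Theorem~\ref{RN} applies to the valuation $K\mapsto\Phi(\conv(K\cup Q_k))$ on $\K^n$ and gives an integrand $\zeta_k$. Suppose that $Q_k\subset K$ and $l\ge k$. For a cube $X$, evaluate $\Phi$ at $\conv((K\cap X)\cup Q_k)$ by means of $\zeta_k$ and of $\zeta_l$. By (E), the two integrands have the same integral over $X\cap\bd K$. So they agree almost everywhere on $\bd K$, and we conclude as before with $\liminf\zeta_k$.
\end{proof}

The following kinematic formula makes precise that every element of $\V$ is a curvature integral with measure coefficients.

\begin{corollary}\label{kin}
For every $\Phi\in\V$ there are Radon measures $\mu_\beta$ on $G$, depending vaguely continuously on $\beta\in[0,1]^d$, such that
\[
\int_G\alpha(g)\,\Phi(gK)\dif g=\int_{\Nor K}\int_G\alpha(gg_a^{-1})\dif\mu_{\beta_a}(g)\dif\sigma_K(a)
\]
for all convex bodies $K$ and all $\alpha\in C_c(G)$. Here $(g_a,\beta_a)$ is any frame for $(a,B_K(a))$.
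\end{corollary}

\begin{proof}
For $\alpha\ge0$ let $f_\alpha$ be the integrand of $\Phi_\alpha$. By uniqueness, $\alpha\mapsto f_\alpha(a_0,\diag\beta)$ extends to a positive linear functional on $C_c(G)$, which defines $\mu_\beta$. Since $G$ is unimodular, $\Phi_\alpha(hK)=\Phi_{\alpha(\cdot\,h^{-1})}(K)$ for $h\in G$. Using uniqueness again, we see that the value of $f_\alpha$ at the pair with frame $(h,\beta)$ is $\int_G\alpha(gh^{-1})\dif\mu_\beta(g)$.
\end{proof}

For invariant valuations we need the next lemma. In $\R^n$ it is contained in a theorem of Knoerr \cite{KnoerrE}. The results of \cite{KnoerrS,KnoerrH,WW} assume continuity, so we give a proof for all three spaces in Appendix~\ref{appendix}.

\begin{lemma}\label{polytopes}
Every upper semicontinuous and $G$-invariant valuation on the convex bodies of $\X$ agrees on polytopes with a linear combination of $V_0,\dots,V_n$.
\end{lemma}

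\begin{proof}[Proof of Corollary~\ref{hadwiger}]
The intrinsic volumes are continuous invariant valuations, so sufficiency follows from Theorem~\ref{main}(a). Conversely, after subtracting the combination given by Lemma~\ref{polytopes}, we are left with an invariant element of $\V$. It is regular and hence equal to some $\Psi_f$. By uniqueness, $f$ is $G$-invariant, which means that it depends only on the eigenvalues of $B$.
\end{proof}

\section{Proof of Theorems~\ref{RN} and~\ref{main}}\label{proofs}

One direction of Theorem~\ref{main}(a) is contained in the following proposition, which is proved in Appendix~\ref{appendix}.

\begin{proposition}\label{converse}
Let $f:\mathcal B\to[0,\infty)$ be continuous. Then $\Psi_f\in\V$ if and only if $f$ is admissible. In this case $\Psi_f$ is regular and determines $f$.
\end{proposition}

A body of dimension $j<n$ is the intersection of two bodies of dimension $j+1$ with convex union. So two valuations are equal if they agree on bodies with interior points. \emph{In the rest of this section, all bodies have interior points}, except where intersections with cubes or convex hulls of boundary sets are formed.

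\subsection{Gluing}

We first show that a valuation vanishing on polytopes sees only the non-polytopal part of a body, and that such parts can be transplanted.

\begin{lemma}\label{surgery}
Let $\Phi$ be a valuation that vanishes on polytopes. The following statements hold in every chart.
\begin{itemize}
\item[\rm(a)] Let $L_1,\dots,L_k$ be bodies, not all polytopes, with $x(\Sing L_i)\subset\interior L_j$ for $i\ne j$. Then $L=\bigcap L_i$ satisfies $\Sing L=\bigcup\Sing L_i$ and $\Phi(L)=\sum\Phi(L_i)$.
\item[\rm(b)] Let $Q$ be a polytope with $h_Q(u_a)<h_L(u_a)$ for all $a\in\Sing L$. Then $L'=\conv(L\cup Q)$ satisfies $\Sing L'=\Sing L$ and $\Phi(L')=\Phi(L)$.
\end{itemize}
\end{lemma}

\begin{proof}
The statements about $\Sing$ follow from Lemma~\ref{local}.

(a) The compact sets $x(\Sing L_i)$ are pairwise disjoint. Let $X$ be a closed face, of any dimension, of a sufficiently fine cubical grid. If $X$ meets none of these sets, then $L\cap X$ and all $L_i\cap X$ are polytopes or empty, by Lemma~\ref{local}. If $X$ meets $x(\Sing L_i)$, then $X\subset L_j$ for all $j\neq i$. In both cases
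\[
\Phi(L\cap X)=\sum\nolimits_i\Phi(L_i\cap X).
\]
Both sides are valuations in $X$. By induction, the identity holds for every box of the grid, and a large box gives the claim.

(b) Adding the vertices of $Q$ one at a time, we may assume that $Q=\{y\}$ with $y\notin L$. By Lemma~\ref{local}, $h_L$ is piecewise linear near every unit vector of the closed convex cone $U=\{u\mid\langle y,u\rangle\ge h_L(u)\}$. By compactness, $U$ is a finite union of polyhedral cones on which $h_L$ is linear. Choose a polytope $P_1\supset L'$. Then
\[
P=\{y'\in P_1\mid\langle y',u\rangle\le h_L(u)\text{ for all }u\in U\}
\]
is a polytope containing $L$. We have $h_P=h_L$ on $U$ and $h_{L'}=h_L$ outside $U$, so $\min\{h_P,h_{L'}\}=h_L$. Two bodies have convex union if the minimum of their support functions is convex. Thus $P\cap L'=L$, and $P\cup L'=\conv(P\cup\{y\})$ is a polytope. The valuation property gives $\Phi(L')=\Phi(L)$.
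\end{proof}

In particular, if a polytope $P$ contains the non-empty set $x(\Sing L)$ in its interior, then passing from $L$ to $L\cap P$ changes neither $\Sing$ nor $\Phi$. On the sphere, $L$ and $P$ need not lie in a common chart for this, since $P$ may first be intersected with a polytope that contains $L$ in its interior.

\begin{lemma}\label{glue}
Let $L_1,\dots,L_k$ be bodies such that the sets $\Sing L_i$ lie in one chart and are pairwise separated. Let $P$ be a polytope in this chart with $x(\Sing L_i)\subset\interior P$ for all $i$. Then there is a body $L\subset P$ with $\Sing L=\bigcup\Sing L_i$ such that $\Phi(L)=\sum\Phi(L_i)$ for every valuation $\Phi$ that vanishes on polytopes.
\end{lemma}

\begin{proof}
We may assume that no $L_i$ is a polytope and that $L_i\subset P$. The set of points $y$ with $\langle y,u_a\rangle<h_{L_i}(u_a)$ for all $a\in\Sing L_i$ is open and convex. By separation it contains $\bigcup_{j\ne i}x(\Sing L_j)$. So it contains a polytope $Q_i\subset P$ with this union in its interior. By Lemma~\ref{surgery}, the body $L=\bigcap_i\conv(L_i\cup Q_i)$ is as required.
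\end{proof}

\subsection{A Set Function on the Unit Tangent Bundle}

From now on $\Phi\in\V$. For a compact set $E\subset\Sigma$ that lies in a chart, define
\[
\cp(E)=\lim_{\eta\downarrow0}\,\sup\{\Phi(L)\mid\Sing L\subset E^\eta\}.
\]
The bodies $L$ may be taken inside a fixed polytope, so $\cp(E)$ is finite by upper semicontinuity. The set function $\cp$ is monotone, $\cp(\emptyset)=0$, and $\limsup\cp(E_k)\le\cp(E)$ if the $E_k$ accumulate in $E$. By Lemma~\ref{glue},
\begin{equation}\label{super}
\cp(E_1\cup\dots\cup E_k)\ge\cp(E_1)+\dots+\cp(E_k)\qquad\text{if the $E_i$ are pairwise separated.}
\end{equation}

\begin{lemma}\label{near}
Let $E\subset\Nor K$ be compact. There are bodies $L_k\to K$ such that the sets $\Sing L_k$ accumulate in $E$ and $\Phi(L_k)\to\cp(E)$. Moreover, $\cp(\Nor K)=\Phi(K)$.
\end{lemma}

\begin{proof}
Take polytopes $Q$ and $P$ close to $K$ with $Q\subset\interior K$ and $K\subset\interior P$. Let $\Sing L$ be non-empty and contained in a sufficiently small neighborhood of $E$. By Lemma~\ref{surgery}, we may replace $L$ by $\conv((L\cap P)\cup Q)$, which lies between $Q$ and $P$. If $L$ is a polytope, we replace it by $P$. This proves the first claim. It gives $\cp(\Nor K)\le\Phi(K)$ by upper semicontinuity, and the choice $L=K$ gives the reverse inequality.
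\end{proof}

Fix a body $K$, a chart containing it and a point $y_0\in\interior K$. Put $p_a=u_a/\langle x_a-y_0,u_a\rangle$, and take polar bodies with respect to $y_0$. Polarity then exchanges $x_a$ and $p_a$. A \emph{cell} of $K$ is a set of the form
\[
E=\{a\in\Nor K\mid x_a\in X,\ p_a\in Y\},
\]
where $X$ and $Y$ are intersections of finitely many closed halfspaces, possibly none.

\begin{proposition}\label{cut}
Let $E$ be a cell of $K$, let $\ell$ be an affine function of $x_a$ or an affine function of $p_a$, and let $E_\pm=E\cap\{\pm\ell\ge0\}$. Then
\[
\cp(E)\le\cp(E_+)+\cp(E_-).
\]
\end{proposition}

\begin{proof}
Let $E\neq\emptyset$, let $\ell$ be a function of $x_a$, and fix $\eta>0$. All bodies below are chosen within distance $\eta$ of $K$. By Lemma~\ref{near} there is a body $L$ with $\Phi(L)>\cp(E)-\eta$ such that
\begin{equation}\label{nearcell}
\dist(x_a,X)<\eta\quad\text{and}\quad\dist(p_a,Y)<\eta
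\end{equation}
for all $a\in\Sing L$.

A cut could spread $\Sing L$ over whole normal cones, so we first make these cones small. Apply Lemma~\ref{soft} to $L^\circ$, the function $\dist(\cdot,Y)-\eta$ and the set $\{p_a\mid a\in\Sing L\}$. Let $P$ be the resulting polytope and $L'=\conv(L\cup P^\circ)$. By Lemma~\ref{surgery}(b), $\Sing L'=\Sing L$ and $\Phi(L')=\Phi(L)$. If $a\in\Nor L'$ and $x_a\in L$, then $p_a\in P\cap\bd L^\circ$. Thus
\begin{equation}\label{cones}
\dist(p_a,Y)<\eta\qquad\text{for all }a\in\Nor L'\text{ with }x_a\in L .
\end{equation}

Next apply Lemma~\ref{soft} to $L'$, the functions $\mp\ell-\eta$ and the sets $L'\cap\{\pm\ell\ge0\}$. We obtain polytopes $P_\pm$ and put $L_\pm=L'\cap P_\pm$. Since $L_+\cup L_-=L'$ and $\Phi\ge0$,
\begin{equation}\label{split}
\Phi(L)=\Phi(L_+)+\Phi(L_-)-\Phi(L_+\cap L_-)\le\Phi(L_+)+\Phi(L_-).
\end{equation}
Let $a\in\Sing L_\pm$. By Lemma~\ref{local}, $x_a\in x(\Sing L')\cap P_\pm$. Hence $x_a\in L$, $\dist(x_a,X)<\eta$ and $\pm\ell(x_a)>-\eta$. As $P_\pm\to L'$, the sets $\Nor L_\pm$ accumulate in $\Nor L'$. So, by \eqref{cones}, we can choose $P_\pm$ such that \eqref{nearcell} holds on $\Sing L_\pm$.

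As $\eta\to0$, we have $L_\pm\to K$, and the sets $\Sing L_\pm$ accumulate in $E_\pm$. The claim now follows from \eqref{split}.

If $\ell$ is a function of $p_a$, we carry out the same construction with the polar bodies. In the first step, Lemma~\ref{surgery}(a) takes the place of Lemma~\ref{surgery}(b). In the second step we obtain bodies $L_\pm$ with convex union and with $L_+\cap L_-=L'$, and again $\Phi(L)\le\Phi(L_+)+\Phi(L_-)$.
\end{proof}

\subsection{The Integrand and the Lower Bound}

For $g\in G$ and compact $E\subset J$, put
\[
\cp_g(E)=\lim_{\eta\downarrow0}\ \sup_{0<r\le\eta}r^{-d}\,\cp(g\Delta_rE^\eta)\in[0,\infty].
\]
If $r_k\to0$ and the $E_k$ accumulate in $E$, then
\begin{equation}\label{tangent}
\limsup_{k\to\infty}r_k^{-d}\,\cp(g\Delta_{r_k}E_k)\le\cp_g(E),
\end{equation}
and for suitable such sequences the limit exists and equals $\cp_g(E)$. It follows that $\cp_g$ is monotone, that $\limsup\cp_g(E_k)\le\cp_g(E)$, and that $\cp_g(\Delta_sE)=s^d\cp_g(E)$. Define
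\[
F(g,\beta)=\cp_g(\gamma_\beta(C)).
\]
This is a Borel function, because the supremum over a compact interval of radii is upper semicontinuous in $(g,\beta)$. Choose a frame for each $(a,B)\in\mathcal B$ in a Borel measurable way, and let $f(a,B)$ be the value of $F$ at this frame.

\begin{proposition}\label{lower}
For every $\Phi\in\V$ and every body $K$,
\[
\Phi(K)\ge\int_{N^+(K)}f(a,B_K(a))\dif\sigma_K(a).
\]
\end{proposition}

\begin{proof}
Work in a chart containing $K$. For $0<\kappa\le1$, let $N_\kappa$ be the set of $a\in N^+(K)$ with $\delta(a,b)\ge\kappa|a-b|^2$ for all $b\in\Nor K$. These sets exhaust $N^+(K)$ as $\kappa\downarrow0$. Indeed, for $b$ near $a$ such an estimate follows from \eqref{blowup} and \eqref{tensor}. It shows that $x_a$ is the only point with normal $u_a$ and that $u_a$ is the only normal at $x_a$. So $\delta(a,b)>0$ for all $b\ne a$, and compactness takes care of the remaining $b$.

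Fix $\kappa$ and $\eps>0$. Let $\theta(a)=\min\{f(a,B_K(a)),1/\kappa\}$ on $N_\kappa$, and $\theta=0$ elsewhere. Let $a\in N_\kappa$ be a density point of $N_\kappa$ and a Lebesgue point of $\theta$. Let $\psi$ be the parametrization that belongs to the chosen frame $(g,\beta)$, and put $W=\psi((1+\eps)rC)$. We claim that there are arbitrarily small $r$ and compact sets $E\subset\Sigma$ with the following properties.
\begin{itemize}
\item[(i)] $\cp(E)\ge(1+\eps)^{-d}\int_W(\theta-\eps)\dif\sigma_K$.
\item[(ii)] For every $b\in E$ there is $c\in N_\kappa\cap\psi(rC)$ with
\[
\varrho(b,c)\le\min\bigl\{\eps,\ \tfrac\kappa7\dist(\psi(rC),\Nor K\setminus W)\bigr\}.
\]
\end{itemize}
Take $r=r_k$ and $E=g\Delta_{r_k}E_k$ from sequences that realize $F(g,\beta)$ in \eqref{tangent}. The right side of (i) is $(\theta(a)-\eps+o(1))r^d$, so (i) holds for large $k$. By \eqref{blowup} and the density assumption, every point of $E_k$ is within $o(1)$ of $\Delta_r^{-1}g^{-1}(N_\kappa\cap\psi(rC))$. This gives $\varrho(b,c)=o(r)$. Since the distance in (ii) is at least a constant times $\eps r$, the claim follows.

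By Vitali's theorem, finitely many pairwise disjoint sets $W_i$ of this kind cover $N_\kappa$ up to measure $\eps$. The corresponding sets $E_i$ lie in $(\Nor K)^\eps$. By (ii) and Lemma~\ref{sep} they are pairwise separated. Now \eqref{super} and (i) give
\[
\cp\bigl((\Nor K)^\eps\bigr)\ge(1+\eps)^{-d}\Bigl(\int\theta\dif\sigma_K-\frac\eps\kappa-\eps\,\sigma_K(\Nor K)\Bigr).
\]
Let $\eps\to0$, use Lemma~\ref{near}, and let $\kappa\to0$.
\end{proof}

This is enough for the first main result.

\begin{proof}[Proof of Theorem~\ref{RN}]
If \eqref{eqRN} holds, then $\Phi$ clearly vanishes wherever $\Omega$ does. Assume the latter. Then $\Phi\in\V$, and $\Phi$ vanishes on lower-dimensional bodies.

Fix a body $K$. Let $\nu_k$ be the measure that puts the mass $\Phi(K\cap X)$ at the center of each dyadic cube $X$ of side $2^{-k}$. Its total mass is $\Phi(K)$. A subsequence converges weakly to a measure $\nu$ of the same mass, and $\nu$ is carried by $\bd K$. Let $A\subset\bd K$ be compact, and let $L$ be a body that agrees with $K$ in a neighborhood of $A$. Since $\Phi(L)$ is the sum of the non-negative numbers $\Phi(L\cap X)$, we have
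\begin{equation}\label{nu}
\nu(A)\le\Phi(L).
\end{equation}

Taking $L=\conv(K\cap A^\eta)$ and letting $\eta\to0$ gives $\nu(A)\le\Phi(\conv A)$. If $\det S_K=0$ almost everywhere on $A$, then $\Omega(\conv A)=0$ by (E), and so $\nu(A)=0$. By inner regularity and the Radon--Nikodym theorem, $\nu$ is the image under $a\mapsto x_a$ of a measure $\theta\sigma_K$, where $\theta=0$ outside $N^+(K)$.

Let $a\in N^+(K)$ be a Lebesgue point of $\theta$, with chosen frame $(g,\beta)$. Put
\[
X_r=g\{(\xi,t)\mid|\xi_i|\le\tfrac r2(1-\beta_i)\text{ for all }i,\ |t|\le r\},\qquad E_r=\{b\in\Nor K\mid x_b\in X_r\}.
\]
Since $u_a$ is the only normal at $x_a$, the sets $E_r$ shrink to $a$. On them we have $\xi_i=(1-\beta_i)w_i+o(|w|)$, where $w$ is the parameter of $\psi$. So $E_r$ lies between sets of the form $\psi((1\pm o(1))rC)$.

Apply Lemma~\ref{soft} to $K$, the function $\dist(\cdot,X_r)-\eta$ and the set $X_r\cap\bd K$. The body $K\cap P$ agrees with $K$ near this set, and $\Sing(K\cap P)$ accumulates in $E_r$ as $\eta\to0$ and $P\to K$. By \eqref{nu}, $\nu(X_r)\le\cp(E_r)$. Divide by $r^d$ and let $r\to0$. Then \eqref{blowup} and \eqref{tangent} give $\theta(a)\le f(a,B_K(a))$.

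Since $\Phi(K)=\int\theta\dif\sigma_K$, equality holds in Proposition~\ref{lower}. This is \eqref{eqRN} with $\zeta=\hat f$ where $S>0$ and $\hat f$ is finite, and $\zeta=0$ elsewhere.
\end{proof}

\subsection{Averages over the Motion Group}

\begin{lemma}\label{packing}
Let $\Phi\in\V$, let $K_0$ be a body, and let $U\subset G$ be compact. There is a constant $M$ such that
\[
\int_U\Phi(gK)\dif g\le M(\diam\Sing K)^d\qquad\text{for all bodies }K\subset K_0 .
\]
\end{lemma}

\begin{proof}
The integrand is uniformly bounded, by upper semicontinuity and compactness. So it suffices to prove the bound $Mr^d$ when $r>0$ is small and $\Sing K$ is non-empty with diameter at most $r$. After moving $K$ and enlarging $U$, we may assume that $a_0\in\Sing K$. By Lemma~\ref{surgery}, we may also assume that $K$ lies in a small neighborhood of the origin of the standard chart.

Fix a small geodesic ball $A$ with $a_0\in\Nor A$, and let $G_A$ be its group of rotations. In the chart, $A$ is an ellipsoid, so $\delta(c,c')\ge\kappa|c-c'|^2$ on $\Nor A$ for some $\kappa\in(0,1]$. For a large constant $\Lambda$, choose $g_1,\dots,g_N\in G_A$ such that the elements $g_ia_0$ are at least $\Lambda r$ apart and $N$ is at least a constant times $r^{-d}$. Every $b\in\Sing g_iK$ satisfies $\varrho(b,g_ia_0)=|b-g_ia_0|=O(r)$. By Lemma~\ref{sep}, the sets $\Sing g_iK$ are pairwise separated.

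Lemma~\ref{glue} gives a single body $L$, contained in a fixed polytope, that works for all the valuations $\Phi(g\,\cdot)$. Thus
\[
\sum_{i=1}^N\Phi(gg_iK)=\Phi(gL)\qquad\text{for all }g\in G .
\]
Integrate over the compact set $UG_A$. The right side gives at most a constant, and the left side gives at least $N\int_U\Phi(gK)\dif g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
The functional $\Phi_\alpha$ is a valuation that vanishes on polytopes, and it is upper semicontinuous by Fatou's lemma. Moreover,
\[
\Phi_\alpha(hK)-\Phi_\alpha(K)=\int_G\bigl(\alpha(gh^{-1})-\alpha(g)\bigr)\Phi(gK)\dif g .
\]
Regularity follows from Lemma~\ref{packing} and the uniform continuity of $\alpha$. That $\Phi_\alpha$ is a curvature integral then follows from part (a), which is proved below.
\end{proof}

\subsection{Regular Valuations}

In the rest of this section, $\Phi\in\V$ is regular. If $\alpha$ has integral $1$ and sufficiently small support near the identity, then $\Phi(K)\le\Phi_\alpha(K)+(\diam\Sing K)^d$ for $K\subset K_0$. Together with Lemma~\ref{packing} and the definition of regularity, this gives
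\begin{equation}\label{reg}
\cp(E)\le M(\diam E)^d,\qquad\cp(hE)\ge\cp(E)-\omega(h)(\diam E)^d
\end{equation}
whenever $x(E)\subset\interior K_0$ and $h\in G$ is near the identity. Here $M$ and $\omega$ depend on $K_0$, and $\omega(h)\to0$ as $h$ tends to the identity. In particular, $F$ is finite and continuous in $g$, uniformly in $\beta$.

The next lemma shows that the blow-up of $\Phi$ is invariant under $H$, although $\Phi$ itself need not have any symmetry.

\begin{lemma}\label{heis}
Let $E\subset J$ be compact, and let $h_1,\dots,h_N\in H$ be such that the sets $h_iE$ are pairwise separated. Then $\cp_g(\bigcup h_iE)\ge N\cp_g(E)$. In particular, $\cp_g$ is $H$-invariant.
\end{lemma}

\begin{proof}
As $r\to0$, the maps $h_{i,r}=\Delta_rh_i\Delta_r^{-1}$ tend to the identity. Since $G$ is transitive on $\Sigma$, there are $g_{i,r}\in G$ that tend to the identity and satisfy $g_{i,r}a_0=h_{i,r}a_0$. The projective map $h_{i,r}^{-1}g_{i,r}$ fixes the origin and the hyperplane $\{t=0\}$. So its matrix in the homogeneous coordinates $(1,\xi,t)$ is block upper triangular. Conjugation by $\Delta_r=\diag(1,rI,r^2)$ multiplies the blocks above the diagonal by $r$ or $r^2$. Hence $\Delta_r^{-1}h_{i,r}^{-1}g_{i,r}\Delta_r$ also tends to the identity, that is,
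\[
\Delta_r^{-1}g_{i,r}\Delta_r\to h_i .
\]

Let $r_k$ and $E_k$ realize $\cp_g(E)$ in \eqref{tangent}. The sets $E_{i,k}=\Delta_{r_k}^{-1}g_{i,r_k}\Delta_{r_k}E_k$ accumulate in $h_iE$, so they are pairwise separated for large $k$. By \eqref{reg} with $h=gg_{i,r_k}g^{-1}$,
\[
\cp(g\Delta_{r_k}E_{i,k})\ge\cp(g\Delta_{r_k}E_k)-o(r_k^d).
\]
The claim follows from \eqref{super} and \eqref{tangent}.
\end{proof}

\begin{proposition}\label{continuous}
The function $F$ takes the same value at all frames for a given $(a,B)$, and $f$ is continuous on $\mathcal B$.
\end{proposition}

\begin{proof}
Let $\beta\in[0,1]^d$, $\beta''\in(0,1)^d$ and $0<s<1$, and put $\beta'=(1-s)\beta+s\beta''$. We first show that
\begin{equation}\label{lam}
F(g,\beta')\ge(1-s)^dF(g,\beta).
\end{equation}
Let $\lambda=1/(1-s)$. Define $m(w)=\sum m_i(w_i)$, where $m_i(0)=m_i'(0)=0$ and $m_i''$ equals $\beta_i$ on $[-\frac12,\frac12]+\lambda\mathbb Z$ and $\beta_i''$ elsewhere. The sets $\gamma_m(\lambda j+C)$, $j\in\mathbb Z^d$, are images of $\gamma_\beta(C)$ under $H$. By \eqref{tensor} they are pairwise separated. For odd $N$ and $R=N\lambda$, Lemma~\ref{heis} gives
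\[
R^d\,\cp_g(\gamma_{m_R}(C))=\cp_g(\gamma_m(RC))\ge N^dF(g,\beta).
\]
The mean value of $m_i''$ is $\beta_i'$, so the sets $\gamma_{m_R}(C)$ accumulate in $\gamma_{\beta'}(C)$ as $N\to\infty$. This proves \eqref{lam}.

For fixed $s$ and $\beta$, every $\beta'\in(0,1)^d$ close enough to $\beta$ has the above form. Moreover, $F(g,\cdot)$ is upper semicontinuous. So at every $\beta\in[0,1]^d$, the value $F(g,\beta)$ is the limit of $F(g,\beta')$ as $\beta'\to\beta$ within $(0,1)^d$. This implies that $F(g,\cdot)$ is continuous. By \eqref{reg}, $F$ is jointly continuous.

Now let $(g,\beta)$ and $(g',\beta')$ be frames for the same pair. Then $g'=g\vartheta$, where $\vartheta$ is a rotation of $\R^d$, and $F(g',\beta')=\cp_g(\gamma_\beta(\vartheta C))$. The cube $N\vartheta C$ contains $(1-o(1))N^d$ pairwise disjoint translates of $C$ as $N\to\infty$. If $\beta\in(0,1)^d$, then their images under $\gamma_\beta$ are pairwise separated, by \eqref{tensor}. Lemma~\ref{heis} gives $F(g',\beta')\ge F(g,\beta)$, and equality follows by symmetry. For general $\beta$, apply this to $(1-s)B+\frac s2I$ and let $s\to0$. Since the map $G\times[0,1]^d\to\mathcal B$ is proper and onto, $f$ is continuous.
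\end{proof}

The upper bound is where the cuts in both variables are needed.

\begin{proposition}\label{upper}
For every body $K$ we have $\Phi(K)\le\Psi_f(K)$.
\end{proposition}

\begin{proof}
Embed $\Nor K$ into $\R^{2n}$ by the bi-Lipschitz map $a\mapsto(x_a,p_a)$, and use the maximum norm there. Fix $\eps\in\{\frac13,\frac14,\dots\}$. A cubical grid of small mesh $R$ divides $\Nor K$ into cells. For each non-empty cell $E$, let $E^*=\Nor K\cap E^{\eps R}$. The constants $M_1,M_2$ below do not depend on $\eps$ and $R$.

A point lies in at most $2^{2n}$ of the sets $E^*$. It lies in only one of them unless it is within $\eps R$ of a hyperplane of the grid. By averaging over all translates of the grid, we can choose the grid such that
\[
\int_{\Nor K}\Bigl(\sum\nolimits_E\mathbf 1_{E^*}-1\Bigr)\dif\sigma_K\le M_1\eps .
\]

Subdivide $E$ by the grid of mesh $\eps R$, and pick a point in each non-empty piece. The balls of radius $\eps R$ in $\Nor K$ around these points lie in $E^*$, have bounded overlap, and have measure comparable to $(\eps R)^d$. So Proposition~\ref{cut} and \eqref{reg} give $\cp(E)\le M_2\,\sigma_K(E^*)$. Put
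\[
\theta_R(a)=\max\Bigl\{\frac{\cp(E)}{\sigma_K(E^*)}\ \Big|\ a\in E^*\Bigr\}\le M_2 .
\]
By Lemma~\ref{near} and Proposition~\ref{cut},
\[
\Phi(K)\le\sum\nolimits_E\cp(E)\le\int_{\Nor K}\theta_R\dif\sigma_K+M_1M_2\,\eps .
\]
By Fatou's lemma, it remains to show that
\begin{equation}\label{density}
\limsup_{R\to0}\theta_R(a)\le f(a,B_K(a))\qquad\text{for every normal element }a .
\end{equation}

Let $(g,\beta)$ be a frame for $(a,B_K(a))$, with parametrization $\psi$. For $b$ near $a$ write $g^{-1}b=(\xi,t,z)$, and put
\[
\tilde w_i(b)=\frac{\xi_i}{1-\beta_i}\quad\text{if }\beta_i\le\tfrac12,\qquad\tilde w_i(b)=\frac{z_i}{\beta_i}\quad\text{if }\beta_i>\tfrac12 .
\]
By \eqref{blowup}, $\tilde w(\psi(w))=w+o(|w|)$. A bound on $\xi_i$ is a linear inequality in the homogeneous coordinates of the point of $b$. A bound on $z_i$ is a linear inequality in those of its hyperplane. Near $a$, a bound on $\tilde w_i$ is therefore an affine inequality in $x_b$ or in $p_b$.

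Fix a large $N$ and let $r=R/N$. Let $E$ be a cell of the grid with $a\in E^*$, and put
\[
E_j=\{b\in E\mid\tilde w(b)\in r(j+C)\},\qquad j\in\mathbb Z^d .
\]
By Proposition~\ref{cut}, $\cp(E)\le\sum_j\cp(E_j)$. The indices $j$ with $E_j\ne\emptyset$ stay in a finite set as $R\to0$, and the sets $\Delta_r^{-1}g^{-1}E_j$ accumulate in $\gamma_\beta(j+C)$. By \eqref{tangent}, Lemma~\ref{heis} and \eqref{blowup},
\[
\cp(E_j)\le(F(g,\beta)+o(1))\,r^d=(F(g,\beta)+o(1))\,\sigma_K\bigl(\psi(r(j+C))\bigr).
\]
If $N$ is large enough, depending on $\eps$ and $a$, then $\psi(r(j+C))\subset E^*$ whenever $E_j\ne\emptyset$. These sets overlap only in null sets. Summing over $j$ gives $\cp(E)\le(F(g,\beta)+o(1))\sigma_K(E^*)$, which is \eqref{density}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
By Propositions~\ref{converse}, \ref{continuous} and~\ref{upper}, it only remains to prove that $\Phi(K)\ge\Psi_f(K)$. Work in a chart containing $K$, take an interior point of $K$ as the origin, and put
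\[
K_\eps=\bigl((K+\eps B^n)^\circ+\eps B^n\bigr)^\circ .
\]
Adding $\eps B^n$ transforms normal bundles by $(x,u)\mapsto(x+\eps u,u)$. This removes the eigenvalue $1$ from $B_K$ and does not create the eigenvalue $0$. Polarity transforms them by the involution $(x,u)\mapsto(u/\langle x,u\rangle,x/|x|)$, which exchanges the multiplicities of the eigenvalues $0$ and $1$. So almost every element of $\Nor K_\eps$ belongs to $N^+(K_\eps)$, and Proposition~\ref{lower} gives $\Phi(K_\eps)\ge\Psi_f(K_\eps)$.

Moreover, $\Nor K_\eps$ is the image of $\Nor K$ under a smooth map that tends to the identity in $C^1$ near $\Nor K$. Since $f$ is continuous, the area formula gives $\Psi_f(K_\eps)\to\Psi_f(K)$. Hence
\[
\Phi(K)\ge\limsup_{\eps\to0}\Phi(K_\eps)\ge\Psi_f(K).\qedhere
\]
\end{proof}

\appendix

\section{Appendix}\label{appendix}

\subsection{Proof of Proposition~\ref{converse}}

The parts that concern \eqref{qc} adapt the classical arguments of \cite{Morrey,Meyers}.

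\smallskip\noindent\emph{Valuation property and regularity.}
If $K\cup L$ is convex, then
\[
\mathbf 1_{\Nor(K\cup L)}+\mathbf 1_{\Nor(K\cap L)}=\mathbf 1_{\Nor K}+\mathbf 1_{\Nor L}.
\]
Two normal bundles have the same tangent plane almost everywhere on their intersection. So $\Psi_f$ is a valuation.

For a polytope $P$, the operator $B_P$ is almost everywhere an orthogonal projection. Every pair $(a,B)$ with $B$ a projection occurs at an interior point of a smooth piece of some $\Nor P$. Since $f$ is continuous and non-negative, $\Psi_f$ vanishes on polytopes if and only if $f$ vanishes on projections. In this case
\[
\Psi_f(gK)-\Psi_f(K)=\int_{\Sing K}(f\circ g-f)(a,B_K(a))\dif\sigma_K(a).
\]
Regularity follows, because $\sigma_K(\Sing K)$ is at most a constant times $(\diam\Sing K)^d$.

By Section~\ref{charts}, we may use the Euclidean metric of a chart in the remaining steps.

\smallskip\noindent\emph{Necessity of \eqref{qc}.}
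Let $a$, $S$ and $\phi$ be as in \eqref{qc}. By scaling we may assume that $\phi$ is supported in $\interior C$, and we extend it periodically. Take a body $K$ whose boundary near $x_a$ is the graph of $\frac12\langle S\xi,\xi\rangle$ over the hyperplane of $a$. For small $r$ and odd $k$, add $r^2k^{-2}\phi(k\xi/r)$ to this function on $rC$. This gives convex bodies $K_k\to K$. By continuity of $f$,
\[
\lim_{k\to\infty}\bigl(\Psi_f(K_k)-\Psi_f(K)\bigr)=r^d\int_C\bigl(\hat f(a,S+\D\phi)-\hat f(a,S)\bigr)\dif\xi+o(r^d).
\]
If $\Psi_f$ is upper semicontinuous, then the left side is non-positive, and \eqref{qc} follows.

\smallskip\noindent\emph{Sufficiency of \eqref{qc}.}
We first show that
\begin{equation}\label{qcB}
\int\bigl(f(a,B+\D\phi(w))-f(a,B)\bigr)\dif w\le0
\end{equation}
for compactly supported $\phi$ of class $C^{1,1}$ such that $B+\D\phi$ stays in a compact subset of $\{0<B<I\}$. By mollification we may take $\phi$ smooth. Let $m(w)=\frac12\langle Bw,w\rangle+\phi(w)$. Then $\xi(w)=w-\nabla m(w)$ is a diffeomorphism that is linear outside a compact set. The equation $v(\xi(w))=m(w)-\frac12|\nabla m(w)|^2$ defines a function with $\D v=\D m\,(I-\D m)^{-1}>0$. Outside a compact set, $v$ is the quadratic function with Hessian $B(I-B)^{-1}$. Since $f(a,\D m)\dif w=\hat f(a,\D v)\dif\xi$, inequality \eqref{qcB} follows from \eqref{qc}.

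For $0<s<1$ put $f_s(a,B)=f(a,(1-s)B+\frac s2I)$. This function is defined for $-\frac s4I\le B\le(1+\frac s4)I$, and it satisfies \eqref{qcB} in this range. As $s\to0$, we have $\Psi_{f_s}\to\Psi_f$ locally uniformly. So it suffices to show that $\Psi_{f_s}$ is upper semicontinuous.

Let $K_k\to K$. After passing to a subsequence, the measures $f_s(\cdot,B_{K_k})\sigma_{K_k}$ converge weakly. Since $\sigma_{K_k}\to\sigma_K$, the limit is $\theta\sigma_K$ with a bounded function $\theta$. Let $a$ be a normal element of $K$ and a Lebesgue point of $\theta$, and put $B=B_K(a)$. We have to show that $\theta(a)\le f_s(a,B)$.

Near $x_a+u_a$, write $\bd(K_k+B^n)$ as the graph of a convex function $m_k$ over the tangent plane of $K+B^n$. If $r_k\to0$ slowly enough, then the functions
\[
\phi_k(w)=r_k^{-2}m_k(r_kw)-\tfrac12\langle Bw,w\rangle
\]
tend to $0$ in $C^1(C)$, they satisfy $0\le B+\D\phi_k\le(1+o(1))I$ on $C$, and
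\[
\int_Cf_s(a,B+\D\phi_k)\dif w\to\theta(a).
\]
Let $\chi\in C_c^\infty(\interior C)$ with $0\le\chi\le1$. Then $B+\D(\chi\phi_k)=B+\chi\D\phi_k+o(1)$ lies in the admitted range for large $k$. By \eqref{qcB},
\[
\theta(a)\le f_s(a,B)+|C\cap\{\chi\ne1\}|\,\max f(a,\cdot).
\]
The last term can be made arbitrarily small.

\smallskip\noindent\emph{Uniqueness.}
Let $0<B<I$, and let $K$ be a smooth body with $a\in\Nor K$ and $B_K(a)=B$. Let $X$ be a small closed ball around $x_a$. Apply Lemma~\ref{soft} to $K$, the function $\dist(\cdot,X)-\eta$ and the set $K\cap X$. The normal bundles of $K\cap P$ and $K$ agree over $X$, and $x(\Sing(K\cap P))\subset X^\eta$. Let $P\to K$ and then $\eta\to0$. By weak continuity, the $\sigma_{K\cap P}$-measure of the part over $X^\eta\setminus X$ tends to $0$. Hence
\[
\Psi_f(K\cap P)\to\int_{\{b\in\Nor K\mid x_b\in X\}}f(b,B_K(b))\dif\sigma_K(b).
\]
Shrinking $X$ shows that $\Psi_f$ determines $f(a,B)$. By continuity, it determines $f$.\qed

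\subsection{Proof of Lemma~\ref{polytopes}}

We average a signed simplex identity over one vertex, an idea used by Wang and Wu \cite{WW}. For related classifications of simple valuations without continuity, see \cite{Lotz,Fu}.

The intrinsic volume $V_k$ vanishes on bodies of dimension less than $k$, and on $k$-planes it is a positive multiple of the volume. We subtract multiples of $V_0,V_1,\dots$ in turn. It then suffices to consider a space form of dimension $k\ge1$ and an upper semicontinuous invariant valuation $\Phi$ that vanishes on polytopes of lower dimension, and to show that $\Phi$ is a multiple of the volume on polytopes.

On the bodies contained in a fixed polytope $P$, the valuation $\Phi$ is bounded above. The complement in $P$ of a simplex can be cut into at most $k+1$ polytopes. So $\Phi$ is also bounded below on the simplices in $P$.

Next, $\Phi$ is invariant under reflections on simplices (cf.\ \cite[Section 8.3]{KR}). Indeed, let a simplex have the facets $F_i$, and let its inscribed ball have center $y$ and touch $F_i$ at $y_i$. The simplex is dissected into the simplices $T_{ij}=\conv(\{y,y_i\}\cup(F_i\cap F_j))$, $i\ne j$, and $T_{ij}$ is a mirror image of $T_{ji}$.

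For points $x_0,\dots,x_k$ close to each other, put $c(x_0,\dots,x_k)=\pm\Phi(\conv\{x_0,\dots,x_k\})$, with the sign given by the orientation. The function $c$ is bounded, Borel and alternating. It is invariant under motions and changes its sign under reflections. For every nearby point $y$,
\[
c(x_0,\dots,x_k)=\sum_{i=0}^kc(x_0,\dots,x_{i-1},y,x_{i+1},\dots,x_k),
\]
because the signed indicator functions satisfy this identity outside finitely many hyperplanes. Integrate over $y$ against a smooth probability density that has small support and is radially symmetric about $x_0$. For $i\ge1$, the reflection in a hyperplane through the points $x_j$, $j\ne i$, preserves the density and changes the sign of the $i$-th term. So only the term with $i=0$ survives.

Thus $c$ is unchanged by smoothing in $x_0$, and likewise in every other variable. Hence $c$ is smooth near the diagonal. Since it is alternating, Taylor's formula gives
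\[
c(x_0,\dots,x_k)=\omega_{x_0}(x_1-x_0,\dots,x_k-x_0)+O\bigl(\max\nolimits_i|x_i-x_0|^{k+1}\bigr)
\]
in a chart, where $\omega$ is a $k$-form. By invariance, $\omega$ is a constant multiple of the volume form. After subtracting the same multiple of the volume from $\Phi$, we have $\Phi(T)=O((\diam T)^{k+1})$ for simplices $T$. Every polytope can be dissected into $O(r^{-k})$ simplices of diameter at most $r$. Letting $r\to0$ shows that $\Phi$ now vanishes on all polytopes.\qed

\end{document}
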